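\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\IP{{\mathbb P}}\def\IE{{\mathbb E}}\def\IZ{{\mathbb Z}}
\def\cV{{\cal V}}\def\cO{{\cal O}}\def\cK{{\cal K}}\def\cF{{\cal F}}\def\cS{{\cal S}}
\def\Piv{{\rm Piv}}\def\Arm{{\rm Arm}}\def\dU{\partial_{\rm int}U}
\begin{document}

\begin{center}
{\bf STRICT INEQUALITY BETWEEN THE CRITICAL LEVELS OF\\ RANDOM INTERLACEMENTS AND OF THE GAUSSIAN FREE FIELD}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $u_*$ be the critical level for percolation of the vacant set of random interlacements, and $h_*$ the critical level for the excursion sets of the Gaussian free field. We prove that $h_*<\sqrt{2u_*}$ on $\IZ^d$ for every $d\ge3$, on all products $G\times\IZ$ with a sub-Gaussian base of volume exponent $\alpha>1$, and on every transient vertex-transitive graph. The strict inequality was previously known on trees. It follows from an Aizenman--Grimmett inequality for the massless field. This field lacks uniform finite energy, and we show instead that it stays of order one near a pivotal site.
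\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The vacant set $\cV^u$ of random interlacements \cite{Sz10,Te} and the excursion sets $\{\varphi\ge h\}$ of the Gaussian free field are the two basic percolation models whose correlations decay like a Green function. This article is about the relation between their critical levels.

Throughout, $E$ is an infinite connected graph of bounded degree, with edge weights bounded above and away from zero, on which the random walk is transient. We write $g$ for the Green density. The field $\varphi$ is centered Gaussian with covariance $g$. The law of $\cV^u$ is determined by $\IP[\cV^u\supseteq K]=e^{-u\,{\rm cap}(K)}$ for finite $K$. Let $u_*$, respectively $h_*$, be the supremum of the levels at which $\cV^u$, respectively $\{\varphi\ge h\}$, has an infinite component with positive probability. By extending the isomorphism theorem of \cite{Sz12b} to cables, Lupu \cite{Lu} obtained a coupling which shows that
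\[ h_*\le\sqrt{2u_*}. \tag{0.1}\]

Sznitman \cite{Sz12a} studied the products $E=G\times\IZ$, with unit vertical weights, such that for some $\alpha>1$ and $2\le\beta\le\alpha+1$, with $\nu=\alpha-\beta/2$,
\[ |B_G(y,r)|\asymp r^\alpha\ \ (r\ge1),\qquad g\big((y,z),(y',z')\big)\asymp\big(1\vee d_G(y,y')\vee|z-z'|^{2/\beta}\big)^{-\nu}. \tag{0.2}\]
He proved that $u_*<\infty$, and that $u_*>0$ when $\nu\ge1$. Drewitz, Pr\'evost and Rodriguez \cite{DPR1,DPR2} showed that $h_*>0$, and removed the restriction $\nu\ge1$ by means of (0.1). On $\IZ^d$ both transitions are now known to be sharp \cite{DGRS,DGRST}.

These results do not say whether the two transitions take place at corresponding levels, that is, whether (0.1) is an equality. The inequality is strict on regular trees \cite{Sz16} and on many transient trees \cite{AS}, although \cite{AS} also contains a tree with $h_*=u_*=0$. The proofs use the recursive structure of trees. To our knowledge the question has remained open on $\IZ^d$; see the discussion in \cite{Sz19}. We answer it as follows, writing $d$ for the graph distance.

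\begin{theorem}\label{main}
One has $h_*<\sqrt{2u_*}$ in each of the following cases:

{\rm i)} $E=G\times\IZ$ satisfies {\rm(0.2)}, for instance $E=\IZ^d$ with $d\ge3$, or $G$ is the Sierpinski graph;

{\rm ii)} $E$ is a transient vertex-transitive graph with unit weights;

{\rm iii)} $g(x,y)\le c\,(1+d(x,y))^{-\kappa}$ for some $\kappa>1$.
\end{theorem}

The theorem comes from a comparison of connection probabilities, which we now describe. Our standing assumption is that for some $\kappa>0$,
\[ g(x,y)\le c\,(1+d(x,y))^{-\kappa},\qquad x,y\in E, \tag{0.3}\]
and that one of the following two conditions holds.

\medskip\noindent
{\bf (F)} $\kappa>1$.

\smallskip\noindent
{\bf (C)} The volume of balls is bounded by a polynomial in the radius, and every vertex lies on a doubly infinite geodesic. Moreover, there is $k\ge1$ such that any finite set separating a finite connected set from infinity has a $k$-connected subset which also does so.

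\medskip\noindent
Here $S$ \emph{separates $A$ from infinity} if it meets every infinite self-avoiding path starting in $A$. A set is \emph{$k$-connected} if any two of its points are joined by a chain in the set with steps of length at most $k$. We check in the Appendix that the three cases of Theorem \ref{main} satisfy the standing assumption. Condition (C) is needed for $\IZ^3$ and for the low-dimensional products.

Given an integer $L\ge1$, a pair of finite sets $A\subseteq U$ is \emph{$L$-admissible} if $A$ is connected and contains a ball of radius $L$, $d(A,U^c)>L$, and $U^c$ has no finite component. We write $\dU$ for the set of points of $U$ having a neighbor outside $U$.

\begin{theorem}\label{comp}
For every $h_0>0$ there are $\delta\in(0,1]$ and $c,c'>0$ with the following property. For all $L$-admissible pairs and all $h\in[-\delta,h_0]$, setting $u=\frac12(h+\delta)^2$,
\[ \IP\big[A\stackrel{\cV^u}{\longleftrightarrow}\dU\big]\ \ge\ \IP\big[A\stackrel{\{\varphi\ge h\}}{\longleftrightarrow}\dU\big]-c\,|A|\,e^{-c'L^\kappa}. \tag{0.4}\]
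\end{theorem}

Lupu's coupling gives (0.4) with $\delta=0$. The gain $\delta$ does not depend on $U$, and this is what separates the critical levels. The same argument shows that the critical excursion set becomes strictly supercritical under any independent sprinkling, see Remark \ref{rem}.

Let us comment on the proof. The vacant set dominates a local enhancement of the excursion set (Proposition \ref{coupling}). We follow Aizenman and Grimmett \cite{AG} and bound the derivative of a connection probability in the level by its derivative in the strength of the enhancement. For independent percolation this is done by changing the configuration near a pivotal site at bounded cost. For the free field the cost is Gaussian in the surrounding values. Pivotality is a rare event, so it could in principle force these values to be large. A related difficulty is handled in \cite{DGRS} by multi-scale bridging, under a hypothesis that is eventually shown to be void.

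We control the two signs of the field separately. A connection event is decided by exploring open clusters. Every site revealed in this way is close to an open site, and a maximum principle then bounds the field on the closed side. Under (C) the same event is also decided by exploring closed clusters, and this gives the opposite bound. Under (F) we obtain the opposite bound from a decomposition into scales. The maximum principle is a variant of the expectation bounds that Schramm and Sheffield \cite{SS} proved for contour lines of the planar field.

We do not settle the main open problem for these models, the absence of an infinite cluster at the critical level in low dimension. Nor do we obtain the full two-parameter phase diagram asked for in \cite{Sz19}.

The article is organized as follows. Section 1 contains the Gaussian facts we need and the enhanced coupling. Section 2 bounds the field conditionally on connection events. Section 3 proves the differential inequality, and Section 4 deduces Theorems \ref{main} and \ref{comp}. The Appendix verifies the geometric assumptions and the finiteness of $h_*$.

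Positive constants $c,c'$ may change from line to line, whereas numbered constants are fixed. They depend on $E$ and, from Section 2 on, on the parameters $h_0$ and $s_1$ introduced there. They never depend on $A$, $U$ or $L$.

\section{Notation and preliminary facts}

We write $B(x,r)$ for the closed ball in the graph distance and $V(r)=\sup_x|B(x,r)|$. The weights are $\rho_{x,y}$, and $\rho(x)=\sum_y\rho_{x,y}$. The walk $X$ has transition probabilities $p_{x,y}=\rho_{x,y}/\rho(x)$, which are at least some $p_0>0$ along edges. We set $g_*=\sup_xg(x,x)<\infty$ and $t^\pm=\max(\pm t,0)$. Since $V(r)\le e^{cr}$ for $r\ge1$, both (F) and (C) imply
\[ \sum_{n\ge0}V(n)\,e^{-\lambda n^\kappa}<\infty\quad\mbox{for all }\lambda>0. \tag{1.1}\]

For a finite set $D$, let $H_Db(z)=E_z[b(X_{T_D})]$ be the harmonic extension of the function $b$, where $T_D$ is the exit time from $D$. Let $g_D$ be the Green density of the walk killed at time $T_D$. Then
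\[ {\rm Cov}\big(\varphi_y,H_D\varphi(z)\big)=g(z,y)-g_D(z,y). \tag{1.2}\]
We work with the shifted field $\psi=\varphi+a$, where $a$ is a real number. Given $\psi=b$ outside $D$, its restriction to $D$ is Gaussian with mean $H_Db$ and covariance $g_D$. Its density is proportional to
\[ \exp\Big\{-\frac12\sum_{\{y,y'\}\cap D\ne\emptyset}\rho_{y,y'}(\psi_y-\psi_{y'})^2\Big\}. \tag{1.3}\]
In particular, given all other values, $\psi_y$ is Gaussian with mean $\mu_y=\sum_{y'}p_{y,y'}\psi_{y'}$ and variance $1/\rho(y)$.

\begin{lemma}\label{conc}
Let $R\ge20$, $D=B(x,R)$ and $Y=\max_{z\in B(x,R/2)}H_D|\varphi|(z)$. With $c_1=\sqrt{g_*}+1$,
\[ \IP[Y>c_1]+\IE[(Y-c_1)^+]\le c\,e^{-c'R^\kappa}. \tag{1.4}\]
\end{lemma}

\begin{proof}
Fix $z\in B(x,R/2)$. The variable $H_D|\varphi|(z)$ has mean at most $\sqrt{g_*}$. It is the maximum, over all choices of signs, of the centered Gaussian variables $\sum_y\pm P_z[X_{T_D}=y]\,\varphi_y$. Since $g\ge0$, their variances are at most
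\[ {\rm Var}\big(H_D\varphi(z)\big)=E_z[g(X_{T_D},z)]\le cR^{-\kappa}. \]
Gaussian concentration gives $\IP[Y\ge\sqrt{g_*}+t]\le V(R)\,e^{-ct^2R^\kappa}$ for $t>0$. The claim follows from (1.1).
\end{proof}

We now define the enhanced model. Let $\xi_y$, $y\in E$, be independent Bernoulli variables with parameter $s$, independent of $\varphi$. We call them \emph{coins}. The \emph{open} sites are the elements of
\[ \cO=\cO(a,s)=\{y:\psi_y\le0\}\ \cup\ \{y:\ \xi_y=1\mbox{ and }\psi\le1\mbox{ on }B(y,1)\}, \tag{1.5}\]
and all other sites are \emph{closed}. The set $\cO$ is decreasing in $\psi$ and increasing in $\xi$. By symmetry, $\cO(a,0)$ has the law of $\{\varphi\ge a\}$.

The \emph{type} $\tau_y$ of a site $y$ is the interval containing $\psi_y$, among $(-\infty,0]$, $(0,1]$ and $(1,\infty)$. The state of $y$ depends only on $\xi_y$ and on the types in $B(y,1)$. Note also that
\[ \psi\le1\mbox{ at open sites},\qquad\psi>0\mbox{ at closed sites}. \tag{1.6}\]

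\begin{proposition}\label{coupling}
There is $s_0\in(0,\frac12]$ such that for all $u\ge0$, the set $\cV^u$ stochastically dominates $\cO(\sqrt{2u},s_0)$.
\end{proposition}

\begin{proof}
We use the following consequence of \cite[Theorem 3.1]{Zh}, a variant of \cite[Theorem 3]{Lu}. Consider a finite network with a marked vertex $v_0$. Run the continuous-time walk from $v_0$ until its local time at $v_0$ equals $u$. Then the set of unvisited vertices stochastically dominates $\{\eta+\sqrt{2u}\le0\}$, where $\eta$ is the free field pinned at $v_0$.

Apply this to a transient weighted graph in which the complement of a finite set $W$ has been collapsed to $v_0$. A set $K\subseteq W$ is unvisited with probability $e^{-u\,{\cal C}}$, where ${\cal C}$ is the effective conductance between $K$ and $W^c$. As $W$ exhausts the graph, ${\cal C}$ tends to ${\rm cap}(K)$ and $\eta$ converges in law to $\varphi$. Hence, on every transient weighted graph,
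\[ \cV^u\mbox{ stochastically dominates }\{\varphi+\sqrt{2u}\le0\}. \tag{1.7}\]

Now insert a midpoint in each edge of $E$, and give both halves twice the original weight. Neither the capacities of subsets of $E$ nor the Green density on $E$ change. So the vacant set $\cV'$ and the shifted field $\psi'$ of the new graph, with $a=\sqrt{2u}$, restrict on $E$ to copies of $\cV^u$ and $\psi$. A vertex all of whose neighbors lie in $\cV'$ lies in $\cV'$ itself. By (1.7) for the new graph, $\cV^u$ therefore dominates
\[ \{y\in E:\ \psi_y\le0,\mbox{ or }\psi'\le0\mbox{ at all midpoints adjacent to }y\}. \tag{1.8}\]

Given $\psi$, the midpoint values are independent. The value on $\{y,y'\}$ is Gaussian with mean $\frac12(\psi_y+\psi_{y'})$ and variance $(4\rho_{y,y'})^{-1}$. When $\psi_y,\psi_{y'}\le1$, it is negative with probability at least some $q\in(0,1)$ depending only on $E$.

Mark each half-edge independently with probability $q/2$. The edges having a marked half are independent and have density at most $q$. We can thus arrange that the midpoint value is negative on every such edge with $\psi_y,\psi_{y'}\le1$. The vertices all of whose half-edges are marked are independent, with density at least $s_0=(q/2)^\Delta$, where $\Delta$ is the maximal degree. After thinning them to density $s_0$, we see that the set (1.8) contains a copy of $\cO(a,s_0)$.
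\end{proof}

\section{The field conditioned on a connection event}

The first lemma says that a field conditioned on prescribed types stays bounded above, provided every constraint is close to an upper constraint. It is in the spirit of the expectation bounds of \cite{SS}.

\begin{lemma}\label{pin}
Let $D$ be finite and $\Lambda\subseteq D$. Let $Q$ be the law {\rm(1.3)} with boundary values $b$, conditioned on prescribed types at the sites of $\Lambda$. Let $Z\subseteq\Lambda$ be the set of sites whose prescribed type is not $(1,\infty)$. Assume that every site of $\Lambda$ is within distance $\ell$ of $Z\cup D^c$. Then
\[ E^Q\Big[\big((\psi_z-H_Db^+(z))^+\big)^2\Big]\le c(\ell),\qquad z\in D. \tag{2.1}\]
\end{lemma}

\begin{proof}
Set $w=1+H_Db^+$ and $m(y)=\|(\psi_y-w(y))^+\|_{L^2(Q)}$, and let $\overline m=\max_Dm<\infty$. The function $w$ is harmonic in $D$ and at least $1$. The function $m$ vanishes on $Z\cup D^c$.

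Let $y\in D\setminus Z$. Given all other values, $\psi_y$ is Gaussian with mean $\mu_y$ and variance $1/\rho(y)$, possibly conditioned to exceed $1$. In both cases $(\psi_y-\mu_y\vee1)^+$ is stochastically dominated by $\rho(y)^{-1/2}|N|$, with $N$ standard normal. For $\mu_y<1$ this uses the fact that the Gaussian hazard rate is increasing. Since $w\ge1$ and $w$ is harmonic,
\[ (\mu_y\vee1-w(y))^+=(\mu_y-w(y))^+\le\sum_{y'}p_{y,y'}\,(\psi_{y'}-w(y'))^+ . \]
Minkowski's inequality gives $m(y)\le\sum_{y'}p_{y,y'}m(y')+c$.

We iterate this bound $\ell$ times along the walk stopped on $Z\cup D^c$. From a site of $\Lambda$ the walk is stopped by time $\ell$ with probability at least $p_0^\ell$. Hence
\[ m(y)\le(1-p_0^\ell)\,\overline m+c\,\ell,\qquad y\in\Lambda. \tag{2.2}\]

Now let $y\in D\setminus\Lambda$. Given the values on $\Lambda$, the variable $\psi_y$ is Gaussian with mean $H_{D\setminus\Lambda}\psi(y)$ and variance at most $g_*$. Moreover $w(y)=H_{D\setminus\Lambda}w(y)$. It follows that $m(y)\le H_{D\setminus\Lambda}m(y)+\sqrt{g_*}$. Together with (2.2), this yields
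\[ \overline m\le(1-p_0^\ell)\,\overline m+c\,\ell+\sqrt{g_*}, \]
so $\overline m\le c(\ell)$.
\end{proof}

For the rest of this section and in Section 3, we fix $h_0>0$ and $s_1\in(0,\frac12]$. We consider an $L$-admissible pair $(A,U)$ and assume that
\[ L\ge200,\qquad|a|\le h_0+1,\qquad s_1/2\le s\le s_1. \tag{2.3}\]
For $S\subseteq E$, let $f(S)=1$ if some path in $S$ joins $A$ to $\dU$, and $f(S)=0$ otherwise. Since $U^c$ has no finite component,
\[ f(S)=0\quad\Longleftrightarrow\quad U\setminus S\mbox{ separates $A$ from infinity}. \tag{2.4}\]
We introduce the events
\[ \Piv(x,r)=\{f(\cO)=0,\ f(\cO\cup B(x,r))=1\} \tag{2.5}\]
and
\[ \Arm(y_1,y_2)=\{f(\cO)=0,\ y_1\in\widehat A,\ y_2\in\widehat{\dU}\}. \tag{2.6}\]
Here $\widehat K$ is the union of $K$ and of the sites joined to $K$ by an open path.

To a site $x$ we attach the radius $R_x=\frac1{10}(L+d(x,A))\ge20$ and the ball $D_x=B(x,R_x)$. Let $Y_x$ be the corresponding variable of Lemma \ref{conc}. Let $\cF_x$ be the $\sigma$-algebra generated by all the coins and by the field outside $D_x$. The variable $Y_x$ is $\cF_x$-measurable.

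We need two properties of these balls. First,
\[ \mbox{every path from $A$ to $\dU$ meets }D_x^c. \tag{2.7}\]
Indeed, if $D_x$ meets $A$ then $R_x\le L/9$. So $D_x$ lies within distance $2L/9$ of $A$ and misses $\dU$. Second, under (C),
\[ \mbox{some infinite self-avoiding path starting in $A$ avoids }D_x. \tag{2.8}\]
To see this, take a doubly infinite geodesic $\gamma$ with $B(\gamma(0),L)\subseteq A$. Suppose that $D_x$ contains $\gamma(i)$ and $\gamma(-j)$ with $i,j\ge L$. Then $i+j\le2R_x$, and so $d(x,A)\le R_x+i-L\le3R_x-2L$. This contradicts the definition of $R_x$. Hence one of the two rays of $\gamma$ starting at $\gamma(\pm L)$ avoids $D_x$.

\begin{proposition}\label{two}
Let $z\in B(x,R_x/2)$ and $y_1,y_2\in D_x$. Then
\[ \IE\big[(\psi_z^+)^2\,;\,\Arm(y_1,y_2)\,\big|\,\cF_x\big]\le c\,(1+Y_x)^2\ \IP[\Arm(y_1,y_2)\,|\,\cF_x]. \tag{2.9}\]
Under {\rm(C)}, one also has
\[ \IE\big[\psi_z^-\,;\,\Piv(x,1)\,\big|\,\cF_x\big]\le c\,(1+Y_x)\ \IP[\Piv(x,1)\,|\,\cF_x]. \tag{2.10}\]
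\end{proposition}

\begin{proof}
Write $D=D_x$. Fix the coins and the values $b$ of $\psi$ outside $D$. Then $\cO$ is a function of the types $\tau=(\tau_y)_{y\in D}$, and $H_D|b|(z)\le h_0+1+Y_x$.

\medskip\noindent
\emph{Proof of {\rm(2.9)}: open clusters.} Let $\Sigma$ consist of $y_1$ if $y_1\notin A$, and of $y_2$ if $y_2\notin\dU$. Let $\cK$ be the union of the open clusters that meet $D^c\cup\Sigma$, and set
\[ \Lambda=\{y\in D:\ d(y,\cK\cup D^c\cup\Sigma)\le2\}. \]
Suppose that $\tau'$ agrees with $\tau$ on $\Lambda=\Lambda(\tau)$. Then the two configurations have the same states within distance $1$ of $\cK\cup D^c\cup\Sigma$. So they have the same $\cK$ and the same $\Lambda$. The cells $\{\tau':\tau'=\tau\mbox{ on }\Lambda(\tau)\}$ therefore partition the space of types. Conditionally on a cell, the field has a law $Q$ as in Lemma \ref{pin}.

By (2.7), an open path from $A$ to $\dU$ lies in $\cK$. The open clusters of the points of $\Sigma$ also lie in $\cK$. Hence $\Arm(y_1,y_2)$ is a union of cells. On each of these cells $\Sigma\subseteq\cK$, and $\cK\cap D\subseteq Z$ by (1.6). So Lemma \ref{pin} applies with $\ell=2$. Summing (2.1) over these cells gives (2.9).

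\medskip\noindent
\emph{Proof of {\rm(2.10)}: closed clusters.} Now let $\cK$ be the union of the $k$-connected components of $U\setminus\cO$ that meet $D^c$, and set
\[ \Lambda=\{y\in D:\ d(y,\cK\cup D^c)\le k+1\}. \]
The types on $\Lambda$ determine the states within distance $k$ of $\cK\cup D^c$. As before, we obtain a partition into cells on which $\cK$ and $\Lambda$ are constant.

Let $B$ be any set, and suppose that $f(\cO\cup B)=0$. By (2.4) and (C), some $k$-connected subset of $U\setminus(\cO\cup B)$ separates $A$ from infinity. By (2.8) this subset meets $D^c$, so it is contained in $\cK$. Thus $f(\cO\cup B)=0$ if and only if $\cK\setminus B$ separates $A$ from infinity. Taking $B=\emptyset$ and $B=B(x,1)$, we see that $\Piv(x,1)$ is a union of cells.

The field $1-\psi$ has the law (1.3) with boundary values $1-b$. Up to endpoints, the map $t\mapsto1-t$ permutes the three types. By (1.6) we have $1-\psi<1$ on $\cK$. So on every cell Lemma \ref{pin} applies to $1-\psi$, with $\ell=k+1$. It bounds the conditional mean of $\psi_z^-\le(1-\psi_z)^+$ by $c+H_D(1-b)^+(z)$. Summing over cells gives (2.10).
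\end{proof}

\section{Pivotal sites and the differential inequality}

We keep the assumptions (2.3) and set
\[ \Theta(a,s)=\IE[f(\cO(a,s))]. \]
The variable $f(\cO)$ depends on finitely many types and coins, so $\Theta$ is smooth. Call the coin at $y$ \emph{pivotal} if changing $\xi_y$ changes $f(\cO)$, and let $\pi_y$ be the probability of this event. Russo's formula reads
\[ \partial_s\Theta=\sum_y\pi_y. \tag{3.1}\]

We first turn a pivotal ball into a pivotal coin. Only the upper bound (2.9) on the field is needed for this.

\begin{lemma}\label{surgery}
For $x\in E$ and integers $1\le r\le R_x/4+1$,
\[ \IP[\Piv(x,r)]\le e^{cr}\sum_{y\in B(x,r+3)}\pi_y+c\,e^{-c'R_x^\kappa}. \tag{3.2}\]
\end{lemma}

\begin{proof}
On $\Piv(x,r)$, take a path from $A$ to $\dU$ in $\cO\cup B(x,r)$. It must visit $B(x,r)$. By considering its first and last visits, we see that $\Arm(y_1,y_2)$ occurs for some $y_1,y_2\in B(x,r+1)$. There are at most $e^{cr}$ such pairs. In view of (1.4), it suffices to bound $\IP[\Arm(y_1,y_2),\,Y_x\le c_1]$ by the first term on the right of (3.2), for each pair.

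Fix a path $\gamma$ from $y_1$ to $y_2$ inside $B(x,r+1)$, with at most $2r+3$ vertices. Let $\Gamma$ and $\Gamma'$ be the sets of sites within distance $1$ and $2$ of $\gamma$, respectively. Set $n=|\Gamma'|\le cr$. We have $\Gamma'\subseteq B(x,r+3)\subseteq B(x,R_x/2)$. By (2.9) and Markov's inequality, there is a constant $c_2$ such that
\[ \IP[\Arm(y_1,y_2),\,Y_x\le c_1]\le2\,\IP[F],\quad\mbox{where } F=\Arm(y_1,y_2)\cap\Big\{\sum_{y\in\Gamma'}(\psi_y^+)^2\le c_2n\Big\}. \tag{3.3}\]

Let $\widetilde F$ be the event that $f(\cO)=0$ when all coins in $\Gamma'$ are set to $0$, while $f(\cO)=1$ when they are all set to $1$. This event does not depend on the coins in $\Gamma'$. When it occurs, switching these coins on one at a time produces a setting in which one of them is pivotal. Each setting has probability at least $(s_1/2)^n$, so
\[ \IP[\widetilde F]\le(2/s_1)^n\sum_{y\in\Gamma'}\pi_y. \tag{3.4}\]

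It remains to prove that $\IP[F]\le e^{cn}\,\IP[\widetilde F]$. For $J\subseteq\Gamma$, let $F_J$ be the part of $F$ on which $\{y\in\Gamma:\psi_y>1\}=J$. Take $(\psi,\xi)\in F_J$. Let $\widetilde\psi$ be any field that equals $\psi$ off $J$ and takes values in $(0,1]$ on $J$. We claim that $(\widetilde\psi,\xi)\in\widetilde F$.

If the coins in $\Gamma'$ are set to $0$, a site of $\Gamma'$ is open for $\widetilde\psi$ exactly when $\psi\le0$ there. The states outside $\Gamma'$ are unchanged. So the open set is contained in the original one, and $f=0$. If the coins in $\Gamma'$ are set to $1$, the open set contains the original one. It also contains $\gamma$, because $\widetilde\psi\le1$ on $\Gamma$. By (2.6), $f=1$. This proves the claim.

We now compare the weights (1.3) of $\psi$ and $\widetilde\psi$, with $D=J$. Consider an edge $\{y,y'\}$ with $y\in J$. If $\psi_{y'}\le0$, then $|\widetilde\psi_y-\widetilde\psi_{y'}|\le|\psi_y-\psi_{y'}|$. Otherwise $|\widetilde\psi_y-\widetilde\psi_{y'}|\le1\vee\psi_{y'}$. By the bound in the definition of $F$, the weight of $\widetilde\psi$ is at least $e^{-cn}$ times that of $\psi$.

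Fix the coins and the field off $J$. The values $(\psi_y)_{y\in J}$ compatible with $F_J$ lie in a Euclidean ball of radius $\sqrt{c_2n}$. Its volume is at most $e^{c_2n}\int_{{\mathbb R}^J}e^{-|t|^2}dt\le e^{cn}$. If there is any such value, the whole cube $(0,1]^J$, of volume one, is compatible with $\widetilde F$. Hence $\IP[F_J]\le e^{cn}\,\IP[\widetilde F]$. Summing over the at most $2^n$ sets $J$ completes the proof.
\end{proof}

The next lemma bounds the negative part of the field next to a pivotal site. It is the only place where the proof splits according to (F) or (C).

\begin{lemma}\label{neg}
There are weights $w(r)\ge0$, $r\ge1$, depending only on $E$, with $\sum_rw(r)e^{\lambda r}<\infty$ for all $\lambda>0$, such that for all $x\in E$ and all neighbors $z$ of $x$,
\[ \IE[1+\psi_z^-\,;\,\Piv(x,1)]\le c\sum_{1\le r\le R_x/4+1}w(r)\,\IP[\Piv(x,r)]+c\,e^{-c'R_x^\kappa}. \tag{3.5}\]
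\end{lemma}

\begin{proof}
Under (C), this follows from (2.10) and (1.4), with $w(r)=1_{\{r=1\}}$.

Assume (F). Let $B_0=\emptyset$ and $B_j=B(x,2^j)$ for $j\ge1$. Set
\[ M_j=H_{B_j}\varphi(z),\qquad\zeta_j=M_j-M_{j+1}. \]
Thus $M_0=\varphi_z$, and $M_j$ is the conditional expectation of $\varphi_z$ given the field outside $B_j$. By (1.2) and (0.3),
\[ {\rm Var}\,\zeta_j\le{\rm Var}\,M_j\le c\,2^{-\kappa j}. \tag{3.6}\]
Let $n$ be the largest integer with $2^n\le R_x/4$, and let $t_j=(j+1)^{-2}$. Since $\varphi_z=\sum_{j<n}\zeta_j+M_n$ and $\sum_jt_j<\infty$,
\[ \psi_z^-\le c+\sum_{j<n}(\zeta_j^--t_j)^++(M_n^--1)^+. \tag{3.7}\]
By (3.6), the last term has expectation at most $c\,e^{-c'R_x^\kappa}$.

Fix $j<n$ with ${\rm Var}\,\zeta_j>0$. By (1.2),
\[ {\rm Cov}(\varphi_y,\zeta_j)=g_{B_{j+1}}(z,y)-g_{B_j}(z,y), \]
which is non-negative and vanishes off $B_{j+1}$. We can therefore write $\varphi=\varphi^\perp+\zeta_jv_j$. Here $\varphi^\perp$ is independent of $\zeta_j$, and $v_j\ge0$ is deterministic and supported in $B_{j+1}$.

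Let $G_j$ be the event, depending only on $(\varphi^\perp,\xi)$, that $\Piv(x,1)$ occurs for some negative value of $\zeta_j$. Raising $\zeta_j$ can only close sites, and only inside $B(x,r_j)$, where $r_j=2^{j+1}+1\le R_x/4+1$. Hence $G_j\cap\{\zeta_j\ge0\}\subseteq\Piv(x,r_j)$. By independence, $\IP[G_j]\le2\,\IP[\Piv(x,r_j)]$. Using (3.6), we find
\[ \IE\big[(\zeta_j^--t_j)^+;\Piv(x,1)\big]\le\IE\big[(\zeta_j^--t_j)^+\big]\,\IP[G_j]\le c\,e^{-c't_j^2\,2^{\kappa j}}\,\IP[\Piv(x,r_j)]. \]
Together with (3.7), this gives (3.5) with $w(1)=1$, $w(r_j)=\exp\{-c't_j^2\,2^{\kappa j}\}$, and $w=0$ elsewhere. These weights decay faster than any exponential because $\kappa>1$.
\end{proof}

We can now state the main step.

\begin{theorem}\label{diff}
There is a constant $c_3$ such that under {\rm(2.3)},
\[ -\partial_a\Theta\le c_3\,\partial_s\Theta+c\,|A|\,e^{-c'L^\kappa}. \tag{3.8}\]
\end{theorem}

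\begin{proof}
The derivative in $a$ is the sum over $x$ of the derivatives with respect to a shift of $\psi_x$ alone. Fix $x$, and condition on the coins and on $\psi_y$ for $y\ne x$. Then $f(\cO)=1_{\{\psi_x\le t\}}$ for some $t\in\{-\infty,0,1,\infty\}$. So the contribution of $x$ to $-\partial_a\Theta$ is $\IE[q_x(t);\,|t|<\infty]$, where $q_x$ is the conditional density of $\psi_x$.

For a standard normal variable $N$, the density at $v$ is at most $(1+v^+)P[N>v]$. For $t\in\{0,1\}$ this gives
\[ q_x(t)\le c\,\Big(1+\sum_{z\sim x}\psi_z^-\Big)\,\IP\big[\psi_x>t\,\big|\,\xi,(\psi_y)_{y\ne x}\big]. \]
If $t$ is finite and $\psi_x>t$, then $\Piv(x,1)$ occurs, since $\psi_x$ only affects the states in $B(x,1)$. Therefore
\[ -\partial_a\Theta\le c\sum_x\sum_{z\sim x}\IE[1+\psi_z^-\,;\,\Piv(x,1)]. \]
We apply Lemma \ref{neg} and then Lemma \ref{surgery}, and exchange the sums over $x$ and $y$. This yields
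\[ -\partial_a\Theta\le c\,\Big(\sum_{r\ge1}w(r)\,e^{cr}\,V(r+3)\Big)\sum_y\pi_y+c\sum_xe^{-c'R_x^\kappa}. \]
The series over $r$ converges, and $\sum_y\pi_y=\partial_s\Theta$ by (3.1). The last sum is at most $|A|\sum_nV(n)\,e^{-c'(L+n)^\kappa}$. By (1.1) this is at most $c\,|A|\,e^{-c'L^\kappa}$.
\end{proof}

\section{Separation of the critical levels}

\noindent\emph{Proof of Theorem \ref{comp}.} We may assume that $h_0\ge1$. We may also assume that $L\ge200$, since for smaller $L$ the claim follows by enlarging $c$. Set $\delta=\min(1,s_1/(2c_3))$ and let $|h|\le h_0$. The segment
\[ (a,s)=\big(h+\theta\delta,\ (1+\theta)s_1/2\big),\qquad0\le\theta\le1, \]
stays in the range (2.3). By (3.8), the derivative of $\Theta$ along it is at least $-c|A|e^{-c'L^\kappa}$. Since $\Theta$ is increasing in $s$, we obtain
\[ \Theta(h+\delta,s_1)\ge\Theta(h,0)-c\,|A|\,e^{-c'L^\kappa}. \tag{4.1}\]
The term $\Theta(h,0)$ is the probability on the right of (0.4). Now choose $s_1=s_0$. When $h+\delta\ge0$, Proposition \ref{coupling} shows that $\Theta(h+\delta,s_0)$ is at most the left side of (0.4). \hfill$\square$

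\medskip\noindent
\emph{Proof of Theorem \ref{main}.} By Lemma \ref{classes} the standing assumption holds, and by Lemma \ref{finite} we have $h_*<\infty$. There is nothing to prove if $h_*<0$. Otherwise, take $\delta$ from Theorem \ref{comp} with $h_0=h_*+1$. Set $h=h_*-\delta/2$ and $u=\frac12(h_*+\delta/2)^2$.

Since $h<h_*$, there is a site $o$ that lies in an infinite component of $\{\varphi\ge h\}$ with probability $\theta_0>0$. Let $A=B(o,L)$. By (1.1), we can choose $L$ so large that the error term in (0.4) is at most $\theta_0/2$.

For $R\ge2L$, let $U$ be the union of $B(o,R)$ and of the finite components of its complement. The pair $(A,U)$ is $L$-admissible. By (0.4), $A$ is joined to $\dU$ in $\cV^u$ with probability at least $\theta_0/2$. Letting $R$ tend to infinity shows that $\cV^u$ has an infinite component with positive probability. Hence
\[ \sqrt{2u_*}\ge h_*+\delta/2. \tag{4.2}\]
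This proves the theorem. \hfill$\square$

\begin{remark}\label{rem}\rm\

\smallskip\noindent
1) The parameter $s_1$ in (4.1) is arbitrary, and $\cO(a,s)\subseteq\{\psi\le0\}\cup\{\xi=1\}$. Recall that $h_*\ge0$, see \cite{BLM} and the appendix of \cite{AS}. The above proof therefore gives the following. For every $s>0$ there is $h>h_*$ such that the union of $\{\varphi\ge h\}$ with an independent Bernoulli set of density $s$ percolates with positive probability.

\smallskip\noindent
2) Combining (4.2) with $h_*\ge0$ gives $u_*>0$ under (0.2), including the case $\nu<1$. This was left open in \cite{Sz12a} and first proved in \cite{DPR2}.

\smallskip\noindent
3) Under (0.2), consider two concentric balls of radii $L$ and $2L$ in the anisotropic metric of \cite{Sz12a}, with $L$ an integer. They form an $L$-admissible pair, and their volume is polynomial in $L$. Let $u_{**}<\infty$ be the threshold of \cite{Sz12a} above which the crossing probabilities of these annuli vanish. Let $h_{**}$ be its analogue for $\{\varphi\ge h\}$. Then (0.4) also gives $h_{**}<\sqrt{2u_{**}}$. \hfill$\square$
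\end{remark}

\appendix
\section{Appendix}

We verify the standing assumption in the cases of Theorem \ref{main}, and show that it implies $h_*<\infty$. The parity argument in the first lemma is due to Tim\'ar \cite{Ti}. A graph is \emph{one-ended} if the complement of every finite set has exactly one infinite component.

\begin{lemma}\label{cut}
Let $E$ be one-ended, and let ${\cal Q}$ be a family of cycles of length at most $2k$. Assume that every finite set of edges that has an even intersection with each member of ${\cal Q}$ is the edge boundary of a set of vertices. Then the last property in {\rm(C)} holds.
\end{lemma}

\begin{proof}
Let the finite set $S$ separate the finite connected set $A$ from infinity. Let $W$ be the union of $S$ and of the finite components of $S^c$. It is finite and contains $A$. Let $W_0$ be the component of $W$ containing $A$, and let $O$ be the infinite component of $W_0^c$. Both $O$ and $O^c$ are connected, and $O^c$ is finite.

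Let $\Pi$ be the set of edges between $O$ and $O^c$, and let $S_0$ be the set of their endpoints in $O^c$. Then $S_0$ separates $A$ from infinity. A point of $S_0$ lies in $W_0$ and has a neighbor outside $W$. That neighbor belongs to an infinite component of $S^c$. Hence $S_0\subseteq S$.

Suppose that $S_0$ splits into two non-empty parts at distance greater than $k$. Split $\Pi$ accordingly into $\Pi_1$ and $\Pi_2$. No cycle of ${\cal Q}$ meets both parts, and every cycle has an even intersection with $\Pi$. So $\Pi_1$ is the edge boundary of a set of vertices. The indicator of this set is constant on $O$ and on $O^c$. Hence $\Pi_1$ is empty or equal to $\Pi$, a contradiction. Thus $S_0$ is $k$-connected.
\end{proof}

\begin{lemma}\label{classes}
In each case of Theorem \ref{main}, {\rm(0.3)} holds together with {\rm(F)} or {\rm(C)}.
\end{lemma}

\begin{proof}
Case iii) is (F).

In case i), (0.2) gives polynomial growth, as well as (0.3) with $\kappa=2\nu/\beta$. Vertical lines are geodesics, and $E$ is one-ended because $G$ is infinite. Let ${\cal Q}$ be the family of squares formed by an edge of $G$ and an edge of $\IZ$.

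Consider a finite edge set $\Pi_1$ having an even intersection with every square. Let $\chi(y,z)$ be the parity of the number of edges of $\Pi_1$ on the vertical ray above $(y,z)$. Then $\chi$ changes across an edge exactly when that edge is in $\Pi_1$. This is clear for a vertical edge. For a horizontal edge, it follows by summing over the squares above it. So Lemma \ref{cut} applies with $k=2$, and (C) holds.

In case ii) we use the following classical facts, see \cite[Sections 5 and 14]{Wo}.
\begin{itemize}
\item A transitive graph either satisfies $V(r)\ge cr^4$, or is roughly isometric to $\IZ^m$ with $m\le3$. In the second case, transience forces $m=3$.
\item On a transitive graph, $V(r)\ge cr^m$ implies that the $n$-step transition probabilities are at most $c\,n^{-m/2}$.
\item These probabilities are also at most $c\,e^{-d(x,y)^2/2n}$, by the Carne--Varopoulos bound.
\end{itemize}
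Summing the last two bounds over $n$ gives (0.3) for every $0<\kappa<m-2$. So (F) holds when $V(r)\ge cr^4$.

In the remaining case, (0.3) holds with $\kappa=\frac12$. Being roughly isometric to $\IZ^3$, the graph $E$ has polynomial growth and is one-ended. For the same reason, its cycles are sums modulo $2$ of cycles of bounded length. So Lemma \ref{cut} applies. Finally, transitivity and compactness provide a doubly infinite geodesic through every vertex. Thus (C) holds.
\end{proof}

The last lemma uses a union bound over dyadic families of sites, in the manner of \cite{Sz12a} and \cite{Ra}.

\begin{lemma}\label{finite}
Under the standing assumption, $h_*<\infty$.
\end{lemma}

\begin{proof}
Choose $\theta>1/\kappa$, with $\theta<1$ in case (F), and set $\ell_j=2^{\theta j}$. Let $\cS_0(x)=\{\{x\}\}$. Let $\cS_{j+1}(x)$ consist of the sets $S\cup S'$ such that $S\in\cS_j(x)$, $S'\in\cS_j(y)$ for some $y$ with $d(y,S)\le\ell_j+1$, and $d(S,S')>\ell_j$.

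Every infinite self-avoiding path from $x$ contains a member of $\cS_j(x)$. This follows by induction: first find $S$ on the path, then find $S'$ on the part of the path after its last visit to the $\ell_j$-neighborhood of $S$.

The numbers $N_j=\sup_x|\cS_j(x)|$ satisfy $N_{j+1}\le2^j\,V(\ell_j+1)\,N_j^2$. Since $\sum_j2^{-j}\log V(\ell_j+1)<\infty$, we get $N_j\le e^{c2^j}$. A set $S\in\cS_j(x)$ has $2^j$ points, and by (0.3),
\[ \sum_{y'\in S}g(y,y')\le g_*+c\sum_{i\ge0}2^i\ell_i^{-\kappa}\le c,\qquad y\in S. \]
Thus $\sum_{y\in S}\varphi_y$ has variance at most $c\,2^j$. For $h>0$ it follows that $\IP[\varphi\ge h\mbox{ on }S]\le e^{-c'h^22^j}$. When $h$ is large, the union bound over $\cS_j(x)$ tends to zero as $j\to\infty$. So almost surely $\{\varphi\ge h\}$ has no infinite component.
\end{proof}

\end{document}
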